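\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\Qb{{\overline{\mathbf Q}}}
\def\g{{\mathfrak g}}
\def\n{{\mathfrak n}}
\def\Orb{{\mathcal O}}
\def\Fo{{\mathcal F}}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Arithmeticity of non-holomorphic modular forms on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $G$ be the unitary group of a Hermitian space over an imaginary quadratic field, and let $\pi$ be a discrete series representation of $G(\R)=\Un(p,q)$ whose Hodge numbers form a unimodal sequence. The holomorphic, quaternionic and generic discrete series are three special cases. Under an explicit regularity assumption, we prove that the cusp forms of weight $\pi$ are spanned by forms all of whose Fourier coefficients along the nilpotent orbit of $\pi$ are algebraic. Every Jordan type occurs among these orbits. We also express Petersson norms of algebraic forms as products of values of standard $L$-functions. The proof writes each cusp form as an iterated theta lift from a definite unitary group.
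\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The minimal modular form on quaternionic $E_8$ does not live on a Shimura variety. Pollack \cite{PoE8} nevertheless showed that its Fourier coefficients are integers, apart from one multiple of $\zeta(5)/\pi^4$, and he removed that term by a theta lift from the anisotropic $F_4$ to $G_2$. Behind these examples is a general question: which non-holomorphic automorphic forms have an arithmetic Fourier expansion? The question also arises in Hodge theory, where such forms are cohomology classes on non-algebraic quotients of period domains. Carayol \cite{Car} and Kerr--Pearlstein \cite{KP} proposed to define the arithmeticity of these classes through Fourier coefficients.

For whole spaces of cusp forms, we know of a positive answer for three kinds of discrete series. For holomorphic forms it comes from Shimura varieties \cite{Sh78}. For generic forms it comes from the uniqueness of Whittaker models. For quaternionic forms it is due to Pollack on $G_2$, in even weight at least $6$ \cite{PoG2}, and on $F_4,E_6,E_7,E_8$ \cite{PoAC}. On the quaternionic groups $\Un(2,q)$, Hilado--McGlade--Yan \cite{HMY} constructed some cusp forms with algebraic coefficients, and Kim--Shan \cite{KS} treated certain Eisenstein series. In this paper we show that, on unitary groups, the three kinds belong to one much larger family, and we prove arithmeticity for that family.

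We need some notation to state the results. Let $V$ be a Hermitian space of dimension $n$ and signature $(p,q)$ over an imaginary quadratic field $E$, and let $G=\Un(V)$. A discrete series representation $\pi$ of $G(\R)$ is given by its Harish-Chandra parameter. This is a sequence $\lambda_1>\dots>\lambda_n$ in $\Z+\frac{n-1}{2}$, in which $p$ entries are marked with the sign $+$ and $q$ with the sign $-$. Cut it into maximal \emph{blocks} of constant sign, of sizes $h_1,\ldots,h_k$ and alternating signs $\epsilon_1,\dots,\epsilon_k$. We use the following terms.
\begin{itemize}
\item The $h_i$ are the \emph{Hodge numbers} of $\pi$. They are those of the period domain $\Un(p,q)/\prod\Un(h_i)$.
\item $\pi$ is \emph{unimodal} if $h_1\le\dots\le h_r\ge\dots\ge h_k$ for some $r$.
\item The \emph{gap} $\gamma(\pi)$ is the least difference between entries of different blocks.
\item $\pi$ has \emph{scalar weight} if the entries of each block are consecutive.
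\end{itemize}
Holomorphic forms have $k=2$, quaternionic forms have $h=(1,q,1)$, and generic forms have $h=(1,\dots,1)$. Let $S(\pi)$ be the space of $G(\R)$-maps $F$ from $\pi$ to the cusp forms on $G(\A)$, of any level. To a unimodal $\pi$ we attach a real nilpotent orbit $\Orb_\pi$, whose Young diagram has the $h_i$ as its columns.

\begin{theorem}\label{thm:intro} Suppose $\pi$ is unimodal and $\gamma(\pi)\ge n+2$. Then the generalized Whittaker functionals on $\pi$ can be normalized, independently of the level, so that $S(\pi)$ is spanned by forms all of whose Fourier coefficients along $\Orb_\pi$ are algebraic.
\end{theorem}

The precise statement is Theorem \ref{thm:main}. It is simplest when $h_i=h_{k+1-i}$ for all $i$. Then the coefficients are taken along the unipotent radical of a parabolic subgroup $MU$, and they are indexed by the rational characters $\psi_A$ of $U$ that lie in one open $M(\R)$-orbit.

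\begin{corollary}\label{cor:scalar} Suppose in addition that $h_i=h_{k+1-i}$ and that $\pi$ has scalar weight. There are functionals $w_A$ on $\pi$, permuted by $M(\Qb\cap\R)$ up to algebraic factors, such that
\[\int_{U(\Q)\backslash U(\A)}F(v)(ug_fg_\infty)\psi_A^{-1}(u)\,du=a_F(A,g_f)\,w_A(g_\infty v)\]
for all $F\in S(\pi)$ and $v\in\pi$, with scalars $a_F(A,g_f)$. The space $S(\pi)$ has a basis for which all these scalars lie in $\Qb$.
\end{corollary}

For most forms a gap of $2$ is enough, and the algebraic normalization is then tied to $L$-values.

\begin{theorem}\label{thm:norm} Suppose $\pi$ is unimodal and $\gamma(\pi)\ge2$. Let $\Pi=\pi\otimes\Pi_f$ be a cuspidal representation with a weak base change to $\GL_n(\A_E)$ that is an isobaric sum of unitary cuspidal representations.
\begin{enumerate}
\item The $\Pi_f$-isotypic part of $S(\pi)$ is spanned by forms with algebraic Fourier coefficients.
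\item Assume that $\Pi$ occurs with multiplicity one and has a nonzero coefficient along $\Orb_\pi$. Then every such form $F$ has Petersson norm
\[\langle F,F\rangle\in\Qb\cdot c\cdot\prod_{i=1}^{k-1}L^\Sigma(1,\Pi\times\chi_i^{-1}).\]
Here $c\neq0$ depends only on $E$ and $\pi$, $\Sigma$ is a large finite set of places, and $\chi_i$ is a suitable Hecke character of infinity type $(z/|z|)^{2\kappa_i}$, with $\kappa_i+1$ the last entry of the $i$-th block.
\end{enumerate}
\end{theorem}

The proof is by induction on $k$. A theta lift whose splitting character lies between two blocks reverses all the signs below it, and so merges these blocks. We merge the two largest. This choice makes each Fourier coefficient of weight $\pi$ a period, over a \emph{definite} unitary group, of a Fourier coefficient with $k-1$ blocks against a theta function. The period is a finite sum, and the theory of complex multiplication controls the theta function. After $k-1$ steps the group itself is definite.

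Theta lifts from an anisotropic group are also the source of algebraicity in \cite{PoE8,PoG2}, where one lift suffices. The idea of changing signatures by theta lifts in order to factor periods is due to Harris \cite{Ha}; see \cite{GHL} for factorizations, in the setting of Shimura varieties, of the kind in Theorem \ref{thm:norm}. The transfer of Fourier coefficients under theta lifts was found by Gomez--Zhu \cite{GZ} and Zhu \cite{Zhu} locally, and by Wang \cite{Wa} globally. We prove the form of it that we need in section \ref{sec:FE}.

We make no claim when $\pi$ is not unimodal. Nor do we claim that the coefficients along $\Orb_\pi$ always determine $F$: a form that is generic at infinity may be non-generic at a finite place. Proposition \ref{prop:nonzero} shows that these coefficients do not vanish identically, for any unimodal $h$, once the gap is large.

\subsection{Notation} Write $E=\Q(\delta)\subset\C$ with $\delta/i>0$, and set $\R_0=\Qb\cap\R$. The character $\psi$ of $\Q\backslash\A$ has $\psi_\infty(x)=e^{2\pi ix}$. We put $[H]=H(\Q)\backslash H(\A)$; this has volume one if $H$ is unipotent. Haar measures on finite adelic groups give rational volume to compact open subgroups. Representations of real groups are smooth Fr\'echet representations of moderate growth, and maps between them are continuous. The representation of a compact unitary group with highest weight $\mu$ is $S_\mu$.

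For a rational symplectic space $W$, let $\omega_W=\omega_{W,f}\otimes\omega_{W,\infty}$ be the Schr\"odinger representation on Schwartz functions, with $\omega(w)\omega(w')=\psi(\frac12\langle w,w'\rangle)\omega(w+w')$. Let $\theta_W$ be summation over the rational points. A vector in $\omega_{W,f}$ is \emph{algebraic} if its values are. Archimedean models are always formed with symplectic bases over $\R_0$. An isomorphism of real symplectic spaces gives a metaplectic operator between the models, defined up to sign. If the isomorphism is rational, the adelic intertwiner that preserves $\theta_W$ is the product of this operator and one that preserves algebraic vectors. (Check this on generators of the symplectic group.) Hence our statements about algebraicity do not depend on the models.

\section{Precise statements, and examples}

\subsection{The nilpotent orbit} Suppose $\pi$ is unimodal. Let $c_1\ge\dots\ge c_k$ be the $h_i$ in decreasing order, and $c_{k+1}=0$. By unimodality we can choose \emph{intervals} $I_1\subset\dots\subset I_k=\{1,\dots,k\}$ such that the $h_i$ with $i\in I_j$ are $c_1,\dots,c_j$. Let $\sigma_j$ be the irreducible representation of $\Un(c_j)$, or of its double cover, whose infinitesimal character is the block with index in $I_j\setminus I_{j-1}$. Put $d(\pi)=\prod_j\dim\sigma_j$. This is $1$ in scalar weight.

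We pair self-adjoint endomorphisms $A$ of $V$ with the Lie algebra $\g$ by $(A,X)=\delta^{-1}\tr(AX)$. A nilpotent $A$ will always come with a Jacobson--Morozov grading $V=\bigoplus V[i]$. Thus $V[i]\perp V[j]$ unless $i+j=0$, the map $A$ has degree $-2$, and $A^i:V[i]\to V[-i]$ is bijective for $i\ge 0$. The space
\[V_j=\{x\in V[j-1]:A^jx=0\}\]
is Hermitian for the form $(A^{j-1}x,y)$. These spaces classify $A$ and its grading up to conjugacy, over $\Q$, $\R_0$ or $\R$. We define $\Orb_\pi$ by the condition
\[\dim V_j=c_j-c_{j+1},\qquad V_j\text{ is definite of sign }\epsilon_{\min I_j}.\]
A Jordan block of size $j$ then has the same signature as $(\epsilon_i)_{i\in I_j}$, so the total signature is $(p,q)$, as it must be.

\begin{remark} Over $\C$ this is the Richardson orbit of $\prod\GL_{h_i}$, whose closure contains the associated variety of the annihilator of $\pi$. By \cite{Mat}, no larger orbit supports a Fourier coefficient of weight $\pi$. We will not use this fact.
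\end{remark}

\subsection{Fourier coefficients} The grading of $V$ induces one of $\g$. Set $U=\exp\g_{\ge1}$ and $U_2=\exp\g_{\ge2}$, and let $\psi_A(\exp X)=\psi((A,X))$ on $U_2$. The form $(A,[X,Y])$ is symplectic on $\g_1$. The group $U$ acts on $\rho_A=\omega_{\g_1}$, with $U_2$ acting by $\psi_A$. Define
\[\Wh_A(\pi)=\Hom_{U(\R)}(\pi,\rho_{A,\infty}).\]
An element $g\in G(\R)$ maps this space to $\Wh_{gAg^{-1}}(\pi)$, by $\pi(g)$ and the metaplectic operator. The map is defined up to sign.

Suppose $A$ is rational and $f$ is a smooth function on $[G]$. By the theory of theta functions on Heisenberg groups there is a unique $\beta_A(f)\in\rho_A$ with
\[\int_{[U_2]}f(u_2u)\psi_A^{-1}(u_2)\,du_2=\theta_{\g_1}(\rho_A(u)\beta_A(f)),\qquad u\in U(\A).\]
For $F\in S(\pi)$ and $g\in G(\A_f)$, the map $v\mapsto\beta_A(g\cdot F(v))$ is an element
\[a_F(A,g)\in\rho_{A,f}\otimes\Wh_A(\pi).\]
This is the \emph{Fourier coefficient}. When $\g_1\ne0$ it is of Fourier--Jacobi type.

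An \emph{arithmetic structure} for $\pi$ is a choice, for each $A\in\Orb_\pi$ defined over $\R_0$, of a finite-dimensional $\Qb$-subspace $\Wh^0_A\subseteq\Wh_A(\pi)$ such that
\begin{enumerate}
\item the map $\Wh^0_A\otimes_\Qb\C\to\Wh_A(\pi)$ is injective, and
\item $g\cdot\Wh_A^0=\Wh^0_{gAg^{-1}}$ for $g\in G(\R_0)$.
\end{enumerate}
By (2), one choice serves for all $A$ and for all $V$ of the given signature. We call $F$ \emph{algebraic} if, for all rational $A\in\Orb_\pi$ and all $g$, the coefficient $a_F(A,g)$ is a sum of terms $b\otimes w$ with $b$ algebraic and $w\in\Wh_A^0$.

\subsection{The main theorem} Let $m\ge1$. Call $\Pi_f$ \emph{$m$-good} if, for every unitary Hecke character $\xi$ of $E$ and all large $\Sigma$, the standard $L$-function $L^\Sigma(s,\Pi\times\xi)$ has no zero at $s=\frac{m+1}2$. Write $S(\pi)[\Pi_f]$ for the isotypic part.

\begin{theorem}\label{thm:main} Suppose $\pi$ is unimodal and $\gamma(\pi)>m$. There is an arithmetic structure with $\dim\Wh_A^0\le d(\pi)$, depending only on $E$, $\pi$ and $m$, such that $S(\pi)[\Pi_f]$ is spanned by algebraic forms for every $m$-good $\Pi_f$.
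\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:intro}, Corollary \ref{cor:scalar} and Theorem \ref{thm:norm}(1)]
The Satake parameters of a unitary representation are bounded by those of the trivial representation. So the Euler product converges absolutely for $\mathrm{Re}(s)>\frac{n+1}2$, and every $\Pi_f$ is $(n+1)$-good. This gives Theorem \ref{thm:intro}. If $h$ is symmetric, all Jordan blocks have size congruent to $k$ modulo $2$. Then $\g_1=0$ and $\rho_A=\psi_A$, and the corollary is the case $d(\pi)=1$. The representations in Theorem \ref{thm:norm} are $1$-good by Jacquet--Shalika \cite{JS}.
\end{proof}

For example, take $h=(a,b,a)$ with $b\ge a$ and $\epsilon_1=+$. The group is $\Un(2a,b)$, and $A$ is an $a$-tuple of vectors, with positive definite Gram matrix, in a space of signature $(a,b-a)$. The case $a=1$ is the quaternionic one. For $h=(a,a,a,a)$ the group is $\Un(2a,2a)$, the Levi subgroup is $\GL_a(E)\times\GL_a(E)$, and $A$ consists of an invertible matrix and a definite Hermitian matrix.

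\begin{proposition}\label{prop:nonzero} Suppose $\pi$ is unimodal and $\gamma(\pi)\ge2^k(n+2)$. For each rational $A\in\Orb_\pi$ there is $F\in S(\pi)$ with $a_F(A,1)\ne0$.
\end{proposition}

\section{Fourier expansion of a theta lift}\label{sec:FE}
In this section and the next, $\pi$ is unimodal, $k\ge2$ and $\gamma(\pi)>m$. We first set up a theta lift that merges two blocks. We then compute the Fourier coefficients of the theta kernel and of the lift.

\subsection{Merging two blocks}\label{subsec:merge} Write $I_2=\{r,r+1\}$. Define $\kappa$ so that $\kappa+\frac{m+1}2$ is the last entry of block $r$, and put $\kappa'=n/2$. Then $|\lambda_i-\kappa|\ge\frac{m+1}{2}$ for all $i$. Let $\pi'$ be the discrete series whose parameter is obtained in three steps:
\begin{itemize}
\item reverse the signs of all $\lambda_i<\kappa$;
\item insert the $m$ entries $\kappa+\frac{m-1}2,\dots,\kappa-\frac{m-1}2$, with the sign $\epsilon_r$;
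\item add $\kappa'-\kappa$ to every entry.
\end{itemize}
It is unimodal, with $k-1$ blocks of sizes $c_1+c_2+m,c_3,\dots,c_k$, and $\gamma(\pi')\ge\gamma(\pi)$. Let $V'$ be a Hermitian space of the corresponding signature, and $G'=\Un(V')$. Objects attached to $G'$ carry a prime.

The group $G\times G'$ acts on $W=\Hom_E(V,V')$, preserving $\langle S,T\rangle=\tr_{E/\Q}(\delta^{-1}\tr S^*T)$. The Hamiltonian $H_X(T)=\frac12\langle X\cdot T,T\rangle$ equals $(T^*T,X)$ for $X\in\g$ and $-(TT^*,X)$ for $X\in\g'$. Choose splitting characters $\chi,\chi'$ as in \cite{Ku94}, of infinity types $(z/|z|)^{2\kappa}$ and $(z/|z|)^{2\kappa'}$. We obtain a Weil representation $\omega=\omega_W$ of $G(\A)\times G'(\A)$. At infinity it is the metaplectic action twisted by $\det^\kappa\boxtimes\det^{-\kappa'}$. The finite adelic groups preserve algebraic vectors, since the finite parts of $\chi$ and $\chi'$ take algebraic values. For a cusp form $f'$ on $G'$, set
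\[\theta(\phi,f')(g)=\int_{[G']}\theta_W(\omega(g,x)\phi)f'(x)\,dx.\]
The lift from $G$ to $G'$ is the adjoint of this map.

\begin{proposition}\label{prop:arch}
\begin{enumerate}
\item Up to scalars there is a unique nonzero $G'(\R)$-invariant and $G(\R)$-equivariant bilinear map $\mathrm{pr}:\omega_\infty\times\pi'\to\pi$. Neither $\pi$ nor $\pi'$ corresponds to another irreducible representation.
\item The integral $\int_{G(\R)}(\omega(g)\phi_1,\phi_2)\overline{(gv_1,v_2)}\,dg$, with $v_i\in\pi$, is not identically zero.
\item $\pi$ does not lift to a smaller member of the Witt tower of $V'_\R$.
\end{enumerate}
\end{proposition}
\begin{proof} Let $(p_0,q_0)$ count the signs after the first step, and let $a+b=m$ with $a,b\ge0$. Since $|\lambda_i-\kappa|\ge\frac{m+1}2$, a theorem of Li \cite{Li} says that $\pi$ has a nonzero lift to $\Un(p_0+a,q_0+b)$, cohomologically induced in the good range from $\Un(1)^n\times\Un(a,b)$. When $(a,b)$ is definite of sign $\epsilon_r$, this lift is $\pi'$. Now (2) is \cite[Proposition 1.2]{Ich}, which is unconditional, and (1) follows from Howe duality \cite{Howe}.

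For (3), recall that if $\pi$ lifts to signatures $(r_1,s_1)$ and $(r_2,s_2)$ in different towers, then $r_1+s_2\ge n$ and $s_1+r_2\ge n$ \cite{Paul,SZ}. Say $\epsilon_r=+$. As $\pi$ lifts to $(p_0,q_0+m)$ and $p_0+q_0=n$, it cannot lift to $(p_0+m-j,q_0-j)$ with $j\ge1$. The other sign is symmetric.
\end{proof}

Fix a rational $A\in\Orb_\pi$. Give $\overline V=V/\ker A$ the form $(Ax,y)$, and let $\overline V[i]$ be the image of $V[i+1]$. A Jordan block of size $j$ in $V$ gives one of size $j-1$, and of the same sign, in $\overline V$. By definition, $\Orb_{\pi'}$ consists of these Jordan blocks together with $\nu=c_1+m$ more of size one and sign $\epsilon_r$. Comparing signatures, and using the Hasse principle for Hermitian spaces, we may write
\[V'=\overline V\oplus N,\qquad N\text{ definite of dimension }\nu\text{ and sign }\epsilon_r.\]
This is where unimodality is used. Place $N$ in degree $0$, and let $T_0:V\to\overline V\subset V'$ be the projection. Then $T_0$ has degree $-1$, $T_0^*T_0=A$, and $A'=T_0T_0^*$ lies in $\Orb_{\pi'}$. Let $M'$ be the stabilizer of the grading of $V'$. Set $L=\Un(N)$ and $H=U'L$. The group $L(\R)$ is compact.

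\subsection{Expansion of the kernel} A \emph{cell} is an affine subspace $C=T+Y^\perp$ of $W$, with $Y$ an isotropic rational subspace. A functional on $\omega$ is \emph{supported on $C$} if each $y\in Y$ acts on it by $\psi(\langle y,T\rangle)$. An example is
\[\theta_C(\phi)=\int_{[Y]}\theta_W(\omega(y)\phi)\psi(\langle T,y\rangle)\,dy=\theta_{Y^\perp/Y}(\Lambda_Y\omega(-T)\phi),\]
where $\Lambda_Y:\omega_W\to\omega_{Y^\perp/Y}$ is evaluation at $0$ in the mixed model. Enlarging $Y$ subdivides $C$ into parallel cells $C'$, and $\theta_C=\sum\theta_{C'}$. This is the Fourier series of a smooth function on a torus, so it converges absolutely and locally uniformly.

\begin{lemma}\label{lem:const} Let $\n\subset\g$ be the Lie algebra of a unipotent subgroup. If $H_X$ is constant on $C$ for all $X\in\n$, then $\theta_C\circ\omega(\exp X)=\psi(H_X(C))\theta_C$ for $X\in\n(\A)$.
\end{lemma}
\begin{proof} The hypothesis says that $X\cdot T\in Y$ and $X\cdot Y^\perp\subseteq Y$. Thus $u=\exp X$ satisfies $\Lambda_Y\omega(u)=\Lambda_Y$ and $u^{-1}T-T\in Y$. It follows that
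\[\Lambda_Y\omega(-T)\omega(u)=\Lambda_Y\omega(-u^{-1}T)=\psi(\tfrac12\langle uT,T\rangle)\Lambda_Y\omega(-T).\]
Finally $\langle X^aT,T\rangle=-\langle X^{a-1}T,XT\rangle=0$ for $a\ge2$.
\end{proof}

\begin{proposition}\label{prop:kernel} Set $C_0=T_0+W_{\ge0}$. Whenever the right side converges absolutely,
\[\int_{[U_2]}\theta_W(\omega(u)\phi)\psi_A^{-1}(u)\,du=\sum_{x\in H(\Q)\backslash G'(\Q)}\theta_{C_0}(\omega(x)\phi).\]
\end{proposition}
\begin{proof} For $j\ge1$, let $Z_j$ be the set of $T\in W$ that satisfy
\begin{equation}\tag{$*_i$}(Tx,Ty)=(Ax,y)\qquad\text{for }x\in V_{\ge i},\ y\in V_{\ge2-i}\end{equation}
for all $i\ge j$. The right side is zero when the degrees of $x$ and $y$ add up to more than $2$. The conditions say that $H_X(T)=(A,X)$ on the ideal $\n_j$ of $\g_{\ge2}$ spanned by the corresponding maps $v\mapsto(v,x)y-(v,y)x$. We have $\n_1=\g_{\ge2}$, and $Z_j=W$ for large $j$.

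{\bf The cells of $Z_j$.} For subspaces $P\subseteq V$ and $D\subseteq V'$, let $P\otimes D\subseteq W$ be the span of the maps $v\mapsto(v,x)y$ with $x\in P$, $y\in D$. For $T\in Z_j$ put $D_i=TV_{\ge i}$ and
\[Y_j(T)=\sum_{i\ge j}V_{\ge i}\otimes D_{i+1}^\perp+\sum_{l\ge\max(j,2)}V_{\ge2-l}\otimes D_l.\]
This space is isotropic. Indeed, $V_{\ge1}$ and these $D_l$ are isotropic. For the mixed terms, $D_l\subseteq D_{i+1}$ if $l>i$, and $V_{\ge2-l}\perp V_{\ge i}$ if $l\le i$. The cell $T+Y_j(T)^\perp$ consists of the $T+S$ with
\[SV_{\ge i}\subseteq D_{i+1}\quad(i\ge j),\qquad SV_{\ge2-l}\perp D_l\quad(l\ge\max(j,2)).\]
The $D_i$ with $i\ge j$ are constant on it. For $x,y$ as in $(*_i)$,
\begin{equation}\label{eq:var}((T+S)x,(T+S)y)-(Tx,Ty)=(Sx,Ty)+((T+S)x,Sy)=0.\end{equation}
The first term vanishes by $(*_{i+1})$. The second vanishes because $Sy\perp D_i$; when $i=1$, use $Sy\in D_2$ and $D_2\perp D_1$. So these cells partition $Z_j$. Each is stable under $U_2(\Q)$, because $S=T(u-1)$ satisfies the two displayed conditions.

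{\bf Descending induction.} For a $U_2(\Q)$-invariant functional $\ell$, write $\ell^\natural$ for its average over $[U_2]$ against $\psi_A^{-1}$. We claim that $\theta_W^\natural=\sum_C\theta_C^\natural$, an iterated sum over the cells of $Z_j$. This is trivial for large $j$.

Take a cell of $Z_{j+1}$, and subdivide it by adding $V_{\ge j}\otimes D_{j+1}^\perp$ to $Y$. On each new cell $C'$, the restriction of $T$ to $V_{\ge j}$ is fixed modulo $D_{j+1}$. Hence $C'$ is stable under $U_2(\Q)$, and $D_j$ is constant on it. So is $(Tx,Ty)$ for $x,y\in V_{\ge j}$, since $D_{j+1}\perp D_j$. By Lemma \ref{lem:const}, $\theta_{C'}^\natural=0$ unless these constants equal $(Ax,y)$.

If $j=1$, the surviving cells are those of $Z_1$. If $j\ge2$, then $D_j$ is isotropic on a surviving cell, and we subdivide again by adding $V_{\ge2-j}\otimes D_j$. By \eqref{eq:var}, the left side of $(*_j)$ is constant on each resulting cell. Averaging over $[\exp\n_j]$ therefore deletes the cells outside $Z_j$ and fixes the other terms. This proves the claim. For the cells of $Z_1$, Lemma \ref{lem:const} gives $\theta_C^\natural=\theta_C$.

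{\bf One orbit.} For $T_0$ we have $D_i=V'_{\ge i-1}$ when $i\ge2$. Thus $Y_1(T_0)=W_{\ge1}$, and the cell of $T_0$ is $C_0$. Let $T\in Z_1$. Since $A$ is injective on $V[i]$ for $i\ge1$, the conditions $(*_i)$ make $T$ injective on $V_{\ge1}$. By $(*_1)$ and Witt's theorem, we may move $T$ by $G'(\Q)$ so that $T=T_0$ on $V_{\ge1}$. Then $(*_l)$ gives $(T-T_0)V_{\ge2-l}\perp D_l$, so $T\in C_0$.

The stabilizer of $C_0$ preserves the $D_i$, so it lies in $M'U'$. It contains $U'$, and it meets $M'$ in the stabilizer $L$ of $T_0$.
\end{proof}

\subsection{The coefficients of the lift} Put $\Lambda=\Lambda_{W_{\ge1}}\circ\omega(-T_0)$. It maps $\omega$ onto $\omega_{W[0]}$, both locally and globally. Let $B=\Hom_E(V_1,N)\subseteq W[0]$.

\begin{lemma}\label{lem:split} We have $\omega_{W[0]}=\rho_A\widehat\otimes\overline{\rho}_{A'}\widehat\otimes\omega_B$. The map $\Lambda$ is equivariant for $U\times U'$, which acts on the first two factors.
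\end{lemma}
\begin{proof} For $X,Y\in\g_1\oplus\g_1'$ one has $\langle X\cdot T_0,Y\cdot T_0\rangle=H_{[X,Y]}(T_0)$. So $X\mapsto X\cdot T_0$ embeds $\g_1$, and $\g_1'$ with its form negated, as orthogonal symplectic subspaces of $W[0]$. Both are orthogonal to $B$, because $S^*T_0=0$ and $T_0S^*=0$ for $S\in B$. With $v_i=\dim V[i]$ and $s=\sum_{i\ge1}v_iv_{i+1}$, the rational dimensions of $W[0]$, $\g_1$ and $\g_1'$ are
\[2v_0(v_1+\nu)+4s,\qquad2v_0v_1+2s,\qquad2\nu v_2+2s.\]
The first exceeds the sum of the others by $2\nu(v_0-v_2)=\dim_\Q B$. This gives the decomposition.

Let $u=\exp(X_1+X_2+\cdots)\in U\times U'$, with $X_i$ of degree $i$. The calculation in Lemma \ref{lem:const} now gives $\Lambda\omega(u)=\psi(H_{X_2}(T_0))\,\omega_{W[0]}(X_1\cdot T_0)\Lambda$, which is the equivariance.
\end{proof}

The group $\Un(V_1)\times L$ fixes $T_0$ and the grading. Through $\Lambda$ it acts on $\omega_{W[0]}$ by Weil operators. At infinity this is again the metaplectic action twisted by $\det^\kappa\boxtimes\det^{-\kappa'}$.

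\begin{lemma}\label{lem:decay} For $\phi_f\in\omega_f$, the function $x\mapsto\Lambda\omega(x)\phi_f$ on $G'(\A_f)$ has compact support modulo $H(\A_f)$. For each continuous seminorm $q$ on $\omega_{W[0],\infty}$ and each $R>0$, there is a continuous seminorm $q'$ on $\omega_\infty$ with
\[q(\Lambda\omega(tz)\phi)\le\|t\|^{-R}q'(\phi)\]
for $t\in M'(\R)$ and $z$ in a fixed maximal compact subgroup of $G'(\R)$.
\end{lemma}
\begin{proof} In the mixed model $\phi$ is a Schwartz function on $W_{\le-1}$ with values in $\omega_{W[0]}$. The vector $\Lambda\omega(t)\phi$ is its value at $t^{-1}T_0$, acted on by a Weil operator and a character of $t$. The last two grow polynomially. The orbit $M'T_0\simeq M'/L$ is the variety of graded isometric embeddings $\overline V\to V'$, which is closed in $W[-1]$. By Witt's theorem $M'$ is transitive on its local and adelic points. As $L(\R)$ is compact, $\|t\|$ is bounded by a polynomial in $\|t^{-1}T_0\|$. Both assertions now follow, using the Iwasawa decomposition at the finite places.
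\end{proof}

Cusp forms are bounded and $[H]$ is compact. So Lemma \ref{lem:decay} allows us to insert Proposition \ref{prop:kernel} in the definition of the lift, and to unfold. Integrating over $[U']$ by means of Lemma \ref{lem:split}, we obtain
\begin{equation}\label{eq:lift}
\beta_A(\theta(\phi,f'))=\int_{L(\Q)U'(\A)\backslash G'(\A)}\bigl(1\otimes\beta_{A'}(x\cdot f')\otimes\theta_B\bigr)(\Lambda\omega(x)\phi)\,dx.
\end{equation}
Here a vector of $\rho_{A'}$ is regarded as a functional on $\overline\rho_{A'}$.

\subsection{Separation of cells} The next lemma shows that no information is lost in integrals such as \eqref{eq:lift}.

\begin{lemma}\label{lem:sep} Let $R=\R$ or $\A$. For $x\in H(R)\backslash G'(R)$, let $\ell_x$ be a functional on the Weil representation over $R$, supported on $x^{-1}C_0$ and continuous in $x$. Suppose $|\ell_x(\phi)|$ is bounded by an integrable function of $x$ times a continuous seminorm of $\phi_\infty$ (for each fixed $\phi_f$, if $R=\A$). If $\int\ell_x\,dx=0$, then every $\ell_x$ is zero.
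\end{lemma}
\begin{proof} The subdivisions in Proposition \ref{prop:kernel} give a chain of cells $W=C^{0}\supseteq C^{1}\supseteq\dots\supseteq C^{s}=C_0$, with isotropic spaces $Y^i$. Let $H_i\subseteq G'$ be the stabilizer of $C^0,\dots,C^i$, so that $H_s=H$. The space $Y^{i+1}$ is built from subspaces $D_j$ that are constant on $C^i$. Hence $H_i$ preserves $Y^{i+1}$, and $H_{i+1}(R)\backslash H_i(R)$ injects into the character group of $Y^{i+1}(R)$.

Disintegrate $dx$ over $H_1(R)\backslash G'(R)$. This writes $\int\ell_x\,dx=\int\ell'_z\,dz$, where $\ell'_z$ is supported on $z^{-1}C^1$. Apply this to $\omega(y)\phi$ for all $y\in Y^1(R)$. A finite measure is determined by its Fourier transform, so $\ell'_z(\phi)=0$ for almost all $z$. Letting $\phi$ run through a countable dense set, and using the bound, we get $\ell'_z=0$ for almost all $z$. Now repeat the argument on each fiber, with the translates of $Y^2$, and so on. After $s$ steps $\ell_x=0$ almost everywhere, hence everywhere.
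\end{proof}

\section{The arithmetic structure}\label{sec:arith}
We now construct $\Wh^0$ by induction on $k$. If $k=1$, then $A=0$ and $\Wh_A(\pi)=\pi^*$ is an algebraic representation of $G$. We let $\Wh^0_A$ be a model of it over $\Qb$. For $k\ge2$ we assume that $\Wh^0_{A'}$ has been constructed for $\pi'$. Note that the archimedean objects of section \ref{sec:FE} make sense for any $A$ and $T_0$ defined over $\R_0$.

\subsection{Theta values at a CM point} The space $B$ is a definite Hermitian space. Let $\Phi_0\in\omega_{B,\infty}$ be the Gaussian attached to its complex structure, with $\Phi_0(0)=1$. For $w\in B\otimes\Qb$ put $\partial_w=(2\pi i)^{-1}d\omega_B(w)$. One of the two eigenspaces of $E$ on $B\otimes\Qb$ kills $\Phi_0$. Let $\Fo_t^0$ be the $\Qb$-span of the $\partial_{w_1}\cdots\partial_{w_t}\Phi_0$ with the $w_i$ in the other eigenspace.

The complex spans $\Fo_t$ are the spaces of Hermite functions of degree $t$. They are finite-dimensional, and they are the eigenspaces of the center of $L(\R)$. A metaplectic operator defined over $\R_0$ takes $\Phi_0$ to an algebraic multiple of a Gaussian. So the $\Fo_t^0$ are preserved by changes of model and by isometries over $\R_0$.

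\begin{lemma}\label{lem:CM} There are nonzero constants $\Omega_t$, depending only on $E$, $t$ and $\dim B$, such that $\theta_B(\Phi\otimes\Fo_t^0)\subseteq\Qb\,\Omega_t$ for all algebraic $\Phi\in\omega_{B,f}$.
\end{lemma}
\begin{proof} By Shimura \cite{Sh75}, there is $\Omega\ne0$, depending only on $E$, with the following property. If $f$ is a modular form of weight $\ell\in\frac12\Z$ with algebraic Fourier coefficients, its $j$-th Maass--Shimura derivative takes values in $\Qb\,\Omega^{\ell+2j}$ at the points of $E$. (Half-integral weight reduces to integral weight on multiplying by Dedekind's $\eta$.)

We take $\Omega_t=\Omega^{t+\dim_E(B)/2}$. Diagonalizing $B$, we may assume $\dim_EB=1$. Then $\Phi_0=e^{\pi i\tau x^2}$ with $\tau\in E$, and $\Fo_t^0$ is spanned by $((2\pi i)^{-1}\frac{d}{dx}-\overline\tau x)^t\Phi_0$. Write $t=2j+e$ with $e\in\{0,1\}$. The $j$-th Maass--Shimura derivative of $x^ee^{\pi izx^2}$, in weight $\frac12+e$ and at $z=\tau$, also lies in the line $\Fo_t$. The two vectors have leading coefficients $(\tau-\overline\tau)^t$ and $2^{-j}$, so they differ by an algebraic factor. Now apply Shimura's theorem to $\sum_{x\in\Q}\Phi(x)x^ee^{\pi izx^2}$.
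\end{proof}

Call a functional on $\Fo_t$ \emph{algebraic} if it maps $\Fo_t^0$ into $\Qb\,\Omega_t$.

\subsection{Transfer of Whittaker functionals} Regard $\xi\in\Wh_{A'}(\pi')\otimes\omega_{B,\infty}^*$ as a $U'(\R)$-invariant functional on $\pi'\widehat\otimes\overline\rho_{A',\infty}\widehat\otimes\omega_{B,\infty}$. For $\phi\in\omega_\infty$ and $v'\in\pi'$, set
\[I(\xi)(\phi,v')=\int_{U'(\R)\backslash G'(\R)}(1\otimes\xi)\bigl(xv'\otimes\Lambda\omega(x)\phi\bigr)\,dx\ \in\ \rho_{A,\infty}.\]
We use a fixed Haar measure on $G'(\R)$, and Lebesgue measure for a basis over $\R_0$ on $U'(\R)$. The integral converges by Lemma \ref{lem:decay}. It does not change if $\xi$ is averaged over $L(\R)$.

The space $\Wh^0_{A'}\otimes\C$ is stable under $L(\R_0)$, hence under its closure $L(\R)$. Define
\[\Xi=\Bigl((\Wh^0_{A'}\otimes\C)\otimes\bigoplus_t\Fo_t^*\Bigr)^{L(\R)},\]
where $L(\R)$ acts on functionals through $\pi'\otimes\omega_{W[0],\infty}$. The center of $L(\R)$ has finitely many weights on the first factor, so only finitely many $t$ contribute. The dense subgroup $L(\R_0)$ preserves the algebraic vectors. Hence the invariants, and the projection onto them, are defined over $\Qb$. Let $\Xi^0$ be the resulting $\Qb$-structure on $\Xi$. Fix $\mathrm{pr}$ as in Proposition \ref{prop:arch}, and put
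\[\Wh^0_A=\{w\in\Wh_A(\pi):w\circ\mathrm{pr}=I(\xi)\text{ for some }\xi\in\Xi^0\}.\]

\begin{proposition}\label{prop:structure} The map $I$ is injective on $\Xi$, and $\Wh^0$ is an arithmetic structure.
\end{proposition}
\begin{proof} For $\xi\in\Xi$ the integrand is left invariant under $H(\R)$. Compose it with any continuous functional on $\rho_{A,\infty}$, and apply Lemma \ref{lem:sep}. If $I(\xi)=0$, the integrand vanishes at $x=1$. As $\Lambda$ is onto, $\xi=0$.

Since $\mathrm{pr}$ has dense image, $w\mapsto\xi$ embeds $\Wh^0_A$ in $\Xi^0$. Suppose some $w_i\in\Wh_A^0$ are independent over $\Qb$. Then so are the $\xi_i$, which are therefore independent over $\C$. By injectivity the same holds for the $I(\xi_i)$, and so for the $w_i$. This is condition (1).

Two choices of $T_0$ differ by an element of $G'(\R_0)$. Moving $(A,T_0)$ by $G(\R_0)\times G'(\R_0)$ transports $\Lambda$, $\Fo_t^0$, $\Wh^0_{A'}$ and the measures, up to algebraic factors. The map $\mathrm{pr}$ is equivariant. So the definition is independent of $T_0$, and condition (2) holds.
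\end{proof}

By a \emph{Fourier functional} we mean a $\Qb$-linear combination of coordinates of coefficients $a_F(A,g)$, taken in bases of the algebraic vectors of $\rho_{A,f}$ and of $\Wh_A^0$.

\begin{proposition}\label{prop:transfer} Let $S'\subseteq S(\pi')$ be a subspace of fixed level that is spanned by algebraic forms, and let $\phi_f$ be algebraic. Suppose that for each $F'\in S'$ there is $\Theta_{\phi_f}F'\in S(\pi)$ with
\begin{equation}\label{eq:Theta}\theta(\phi_f\otimes\phi,F'(v'))=(\Theta_{\phi_f}F')(\mathrm{pr}(\phi,v'))\end{equation}
for all $\phi$ and $v'$. Then $\Theta_{\phi_f}$ takes algebraic forms to algebraic forms, and it pulls back Fourier functionals to Fourier functionals.
\end{proposition}
\begin{proof} Replacing $\phi_f$ by $\omega(g)\phi_f$, we need only consider the coefficients at $g=1$. Let $K'$ fix $\phi_f$ and $S'$. By Lemma \ref{lem:decay} and the compactness of $[L]$, the integrand of \eqref{eq:lift} is supported on finitely many double cosets $L(\Q)U'(\A_f)x_jK'$ in $G'(\A_f)$. Their stabilizers in $L(\Q)$ are finite. So \eqref{eq:lift} is a finite rational combination of integrals over $U'(\R)\backslash G'(\R)$.

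Expand $\Lambda\omega(x_j)\phi_f$ as a sum of algebraic tensors $b\otimes b'\otimes\Phi$. Each of them contributes
\[b\otimes I\bigl(\langle b',a_{F'}(A',x_j)\rangle\otimes\theta_B(\Phi\otimes\cdot)\bigr).\]
Average the argument of $I$ over $L(\R)$, beginning with the center. Only the restrictions of $\theta_B(\Phi\otimes\cdot)$ to finitely many $\Fo_t$ matter, and these are algebraic by Lemma \ref{lem:CM}. Thus \eqref{eq:lift} equals $\sum_ib_i\otimes I(\xi_i(F'))$, where the $b_i$ are independent algebraic vectors and the coordinates of $\xi_i(F')\in\Xi$ are Fourier functionals of $F'$.

Comparing with \eqref{eq:Theta}, the coefficient of $\Theta_{\phi_f}F'$ is $\sum b_i\otimes w_i$, with $w_i\circ\mathrm{pr}=I(\xi_i(F'))$. Both assertions follow.
\end{proof}

\subsection{The dimension} The double cover of $\Un(V_1)(\R)$ acts on $J_A=(\Wh^0_A\otimes\C)^*$. Put $e=\dim V_1=c_1-c_2$, and embed $\Un(V_1)(\R)=\Un(e)$ in $\Un(c_1)$ in the standard way.

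\begin{lemma}\label{lem:dim} The representation $J_A$ is contained in $\prod_{j\ge2}\dim\sigma_j$ copies of $\sigma_1|_{\Un(e)}$. In particular, $\dim\Wh_A^0\le d(\pi)$.
\end{lemma}
\begin{proof} This is clear for $k=1$. For $k\ge2$, the space $J_A$ is a quotient of $\Xi^*$. Suppose $I_1=\{r\}$, so that $V_1$ and $N$ have the same sign. By $(\GL,\GL)$-duality, the twisted action of $\Un(V_1)\times L$ is
\begin{equation}\label{eq:Fock}\bigoplus_t\Fo_t=\bigoplus_\mu\bigl(S_\mu\otimes{\det}^{\kappa+\nu/2}\bigr)\boxtimes\bigl(S_\mu\otimes{\det}^{\kappa'+e/2}\bigr)^*,\end{equation}
summed over partitions $\mu$ with at most $e$ parts. Subtracting the half-sum of positive roots from the relevant blocks gives
\[\sigma_1=S_\alpha\otimes{\det}^{\kappa+\nu/2},\qquad\sigma_2=S_\beta\otimes{\det}^{\kappa-(c_2+m)/2},\qquad\sigma_1'=S_{(\alpha,0^m,\beta)}\otimes{\det}^{\kappa'+e/2},\]
where $\alpha$ has $c_1$ nonnegative entries and $\beta$ has $c_2$ nonpositive entries.

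The multiplicity of $S_\mu$ in the restriction of $S_{(\alpha,0^m,\beta)}$ to $\Un(\nu)$ is the number of interlacing chains of $c_2$ steps from $(\alpha,0^m,\beta)$ to $\mu$. Along such a chain the entries in positions $c_1+1,\dots,\nu$ stay zero. So the chain splits into a chain from $\alpha$ to $\mu$ and a Gelfand--Tsetlin pattern with top row $\beta$. The multiplicity is therefore $\dim\sigma_2$ times the multiplicity of $S_\mu$ in $S_\alpha|_{\Un(e)}$. Together with \eqref{eq:Fock} and the lemma for $\pi'$, this proves the lemma for $\pi$.

If $I_1=\{r+1\}$, then $V_1$ and $N$ have opposite signs. The same calculation applies after dualizing, with the roles of $\alpha$ and $\beta$ exchanged.
\end{proof}

\section{Proofs of the theorems}
In the first subsection we show that the lift of section \ref{sec:FE} is surjective. We then prove Theorem \ref{thm:main}, Theorem \ref{thm:norm}(2) and Proposition \ref{prop:nonzero}.

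\subsection{Every cusp form is a lift} Besides Howe duality \cite{Howe,Min,GT} and the tower property of Rallis, we use three known results.

{\bf Conservation} \cite{SZ}. At a nonsplit finite place, the first occurrences of an irreducible representation of $\Un(V_v)$ in the two Witt towers of a given parity have dimensions that add up to $2n+2$.

{\bf Cuspidal supports} \cite{Ku86}, \cite[Chapter 3]{MVW}. Suppose two irreducible representations correspond at such a place. Then the unitary factors of their cuspidal supports correspond, and the one determines the other within a Witt tower. The general linear factors agree up to a twist, except that the side of larger rank has additional characters. These are unramified twists of the splitting character.

{\bf The inner product formula} \cite[Theorem 1.2 and section 11]{GQT}, \cite{Ya}. Suppose all local lifts of a cuspidal $\Pi$ to $V'$ are nonzero, and its global lifts to the smaller members of the tower vanish. Then the lift is cuspidal, and $L(s,\Pi\times\chi^{-1})$ is holomorphic at $s=\frac{m+1}2$. The inner product of two lifts is a nonzero constant times this value times a product of normalized local doubling integrals. At each finite place the local integral is a nonzero functional.

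\begin{proposition}\label{prop:onto} Suppose $\Pi_f$ is $m$-good and occurs in $S(\pi)$. One can choose $V'$, $\chi$, $\chi'$ and an $m$-good $\Pi'_f$ so that \eqref{eq:Theta} defines maps $\Theta_{\phi_f}:S(\pi')[\Pi_f']\to S(\pi)[\Pi_f]$ whose images span the target.
\end{proposition}
\begin{proof} Take an inert prime $v$ at which $\Pi$ is unramified. Twisting by a ring class character, we may assume that $\chi_v$ is ramified. The cuspidal support of $\Pi_v$ consists of unramified characters and the trivial representation of a unitary group in at most one variable. It contains no unramified twist of $\chi_v$. Also, the trivial representation of $\Un(1)$ does not lift to the zero space, since $\chi_v\ne1$. Hence $\Pi_v$ does not lift to any space of dimension less than $n$. By conservation and parity, it lifts to both spaces of dimension $n+m$.

At every other finite place $\Pi$ lifts to at least one space of this dimension. At almost all places it lifts to the unramified one, as the unramified doubling integral shows. The freedom at $v$ lets us satisfy the product formula. So there is a global $V'$, of the signature prescribed in subsection \ref{subsec:merge}, to which all the local lifts are nonzero. Let $\Pi'_f$ be the product of the finite ones. Its Satake parameters give
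\begin{equation}\label{eq:L}L^\Sigma(s,\Pi'\times\chi'^{-1}\xi)=L^\Sigma(s,\Pi\times\chi^{-1}\xi)\prod_{j=1}^mL^\Sigma\bigl(s-\tfrac{m+1}2+j,\xi\bigr).\end{equation}
Hecke $L$-functions have no zero at $s=1,\dots,m$, so $\Pi_f'$ is $m$-good.

The representation $\Pi'_v$ does not lift to a smaller member of the tower of $V_v$. Otherwise its cuspidal support would contain more unramified twists of $\chi_v'$ than it does as the lift of $\Pi_v$. By the tower property, all lifts to $G$ from $S(\pi')[\Pi_f']$ are cuspidal. By Howe duality they are $\pi\otimes\Pi_f$-isotypic. By the uniqueness of $\mathrm{pr}$, they have the form \eqref{eq:Theta}.

The span of the images is stable under $G(\A_f)$. If it were proper, some copy of $\Pi$ would be orthogonal to it, and that copy would have zero lift to $G'$. But Proposition \ref{prop:arch}(3) shows that the inner product formula applies. The $L$-value is nonzero because $\Pi_f$ is $m$-good and local factors have no zeros. The archimedean integral is nonzero by Proposition \ref{prop:arch}(2). So the lift is nonzero.
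\end{proof}

\subsection{Proof of Theorem \ref{thm:main}} The arithmetic structure was constructed in section \ref{sec:arith} from archimedean data and $E$ alone. Lemma \ref{lem:dim} bounds its dimension.

Suppose $k=1$. Then $F\mapsto a_F(0,\cdot)$ identifies $S(\pi)$ with the smooth $G(\Q)$-equivariant functions $G(\A_f)\to\pi^*$. Those with values in $\Wh^0_A$ form an admissible $\Qb$-structure, stable under $G(\A_f)$. Hence each isotypic part is spanned by algebraic forms.

Suppose $k\ge2$, and take $V'$ and $\Pi'_f$ from Proposition \ref{prop:onto}. By induction, $S(\pi')[\Pi'_f]$ is spanned by algebraic forms $F'$. Therefore $S(\pi)[\Pi_f]$ is spanned by the $\Theta_{\phi_f}F'$ with $\phi_f$ and $F'$ algebraic. These are algebraic by Proposition \ref{prop:transfer}. \qed

\subsection{Petersson norms} We prove Theorem \ref{thm:norm}(2), taking $m=1$. For Fourier functionals $a,b$ and a level $K$, put
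\[(a,b)=\sum_Fa(F)\overline{b(F)},\]
summed over an orthonormal basis of $S(\pi)[\Pi_f]^K$. We construct a number $\mathcal L\ne0$, independent of $K$, such that every $\mathcal L\cdot(a,b)$ is algebraic. If $k=1$, the Petersson product is a finite sum, and $\mathcal L$ depends only on $\pi$.

Let $k\ge2$. Being cohomological, $\Pi_f$ has a model over $\Qb$. Let $\phi_1,\phi_2\in\omega_f$ be algebraic and fixed by $K$. On $S(\pi)[\Pi_f]^K$ the inner product formula reads
\[\Theta_{\phi_1}\Theta_{\phi_2}^*=c_0\,L^\Sigma(1,\Pi\times\chi^{-1})\,Z(\phi_1,\phi_2),\]
where $Z(\phi_1,\phi_2)\in\mathrm{End}(\Pi_f^K)$ is given by the doubling integrals at the finite places of $\Sigma$. These have no pole, because the complete $L$-value is finite and the partial one is nonzero. They are values of rational functions of $p^{-s}$ with algebraic coefficients, so $Z(\phi_1,\phi_2)$ is defined over $\Qb$. The constant $c_0\ne0$ collects the archimedean integral and the Dirichlet $L$-values that come from the Tamagawa measures and the Siegel Eisenstein series. Up to $\Qb^\times$ it depends only on $E$ and $\pi$.

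The $Z(\phi_1,\phi_2)$ span a nonzero two-sided ideal of $\mathrm{End}(\Pi_f^K)$. So the identity is an algebraic combination of them. It follows that $c_0L^\Sigma(1,\Pi\times\chi^{-1})\cdot(a,b)$ is an algebraic combination of the numbers $(a\circ\Theta_{\phi_1},b\circ\Theta_{\phi_2})$. By Proposition \ref{prop:transfer}, these are products of Fourier functionals on $G'$. We may thus take $\mathcal L=c_0L^\Sigma(1,\Pi\times\chi^{-1})\mathcal L'$.

Iterate, using \eqref{eq:L}. Each of the $k-1$ spaces between blocks is used exactly once. Up to a constant depending on $E$ and $\pi$, we find that $\mathcal L$ is the product of the $L^\Sigma(1,\Pi\times\chi_i^{-1})$ and of one value $L^\Sigma(1,\chi_i\chi_j^{-1})$ for each pair $\{i,j\}$. The latter values are nonzero. They are also critical, since $\kappa_i-\kappa_j$ is a nonzero integer. By Damerell's theorem \cite{Da}, they depend up to $\Qb^\times$ only on $E$ and $|\kappa_i-\kappa_j|$.

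Under the hypotheses of (2), $S(\pi)[\Pi_f]$ is irreducible, and so the Fourier coefficients are injective on it. Hence some Fourier functionals form a basis of the dual of $S(\pi)[\Pi_f]^K$. Their Gram matrix is $\mathcal L^{-1}$ times an algebraic matrix. An algebraic $F$ has algebraic coordinates in the dual basis. Inverting the matrix gives $\langle F,F\rangle\in\Qb\,\mathcal L$. \qed

\subsection{Nonvanishing} Finally we prove Proposition \ref{prop:nonzero}. Put $G_1=\Un(V_1)$. A cusp form $f$ and a vector $\Phi\in\rho_A$ give a Fourier--Jacobi coefficient
\[s\longmapsto\int_{[U]}f(us)\overline{\theta_{\g_1}(\rho_A(us)\Phi)}\,du.\]
It is an automorphic function on the metaplectic cover of $G_1(\A)$. Genuine functions on this cover are twists of ordinary ones by a character, and we will not distinguish them.

We show by induction on $k$ that, for each irreducible $\sigma\subseteq\sigma_1|_{\Un(e)}$, no nonzero automorphic form on $G_1$ of type $\sigma$ is orthogonal to all the Fourier--Jacobi coefficients of all the $F(v)$. This implies the proposition, and it is trivial for $k=1$.

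For $k\ge2$ take $m=n+2$, and any $V',\chi,\chi'$. Since $2^{k-1}(n+m+2)=2^k(n+2)$, the hypothesis holds for $\pi'$. As $\gamma(\pi)>m+1$, the parameter of $\pi'$ does not contain $\kappa'-\frac{m+1}2$. By the correspondence of infinitesimal characters, $\pi'$ does not lift to a smaller member of the tower of $V_\R$. So all lifts from $S(\pi')$ are cusp forms of weight $\pi$.

Suppose an irreducible automorphic representation $\tau$ of type $\sigma$ is orthogonal to their Fourier--Jacobi coefficients. Insert \eqref{eq:lift} and apply Lemma \ref{lem:sep} with $R=\A$. We find
\begin{equation}\label{eq:van}\int_{[L]}f_1(l)\int_{[G_1]}\theta_B(\omega_B(s,l)\Phi)\,\overline{t(s)}\,ds\,dl=0\end{equation}
for all $t\in\tau$, all $\Phi\in\omega_B$, and all Fourier--Jacobi coefficients $f_1$ on $G_1'=\Un(V_1')$ of forms of weight $\pi'$. By induction and continuity, \eqref{eq:van} holds for every automorphic form $f_1$ on $G_1'$ whose type occurs in $\sigma'_1$.

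The inner integral is a theta lift from $G_1$ to $L$, and $\dim N\ge2e+2$. So the lifts at the finite places are nonzero by conservation, and the $L$-value lies in the range of absolute convergence. The archimedean lift is nonzero by \eqref{eq:Fock}. By the inner product formula, the global lift is nonzero. By the multiplicity count in Lemma \ref{lem:dim}, its type is dual to a constituent $\sigma_L$ of $\sigma_1'|_{L(\R)}$.

On a definite group, automorphic forms of a given type are locally constant sections of a local system on a profinite space. The space $L(\Q)\backslash L(\A_f)$ is closed in $G_1'(\Q)\backslash G_1'(\A_f)$, so such sections extend. Hence every form of type $\sigma_L$ on $L$ is the restriction of a form $f_1$ as above. This contradicts \eqref{eq:van}. \qed

\end{document}
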